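# Boundedness of regular Calabi–Yau cones in unbounded dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix any $\theta>0$. We prove that, in all large dimensions, a simply connected regular Sasaki–Einstein manifold with $b_2=0$ whose volume is at least $\theta$ times that of the round sphere is the link of a weighted complete intersection. The number of equations, their degrees and the weights are bounded in terms of $\theta$ alone. A lower Ricci bound suffices in place of the Einstein condition.

The proof produces many holomorphic functions of bounded growth by the heat flow, and uses them to show that transport along chains of rational curves has essentially finite holonomy.

**Contents.** 1. Introduction. 2. Preparation. 3. Holomorphic functions of bounded growth. 4. Boundedness. 5. Discussions.

## 1. Introduction

Odaka [Od] constructed a proper moduli space of Calabi–Yau cones for each dimension $n$ and each volume density, and Apsley [Ap] has shown that it is projective. The construction starts from the boundedness theorem of Xu–Zhuang [XZ]. The bounds there depend on $n$, and they do not say which cones occur.

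Descriptions valid in all dimensions are known for the largest volumes. Density one characterizes flat space. The next possible density is $2(1-1/n)^n$, attained by the ordinary double point. This was proved by Li–Miao [LM] for cones over K-semistable Fano manifolds, and in [OA] for all klt singularities. The corresponding results for compact Kähler manifolds of positive Ricci curvature are due to Fujita [Fu], K. Zhang [Zh], Li–Miao [LM] and Li–Miao–Zhang [LMZ].

Here we allow an arbitrarily small lower bound on the density and let the dimension grow. We work over $\mathbb C$.

**Main Theorem.** *For every $\theta>0$ there is a constant $C(\theta)$ with the following property. Let $S$ be a compact simply connected regular Sasakian manifold of dimension $2n-1$, with $n\ge C(\theta)$, such that*
$$b_2(S)=0,\qquad \operatorname{Ric}\ge 2n-2,\qquad \operatorname{vol}(S)\ge\theta\operatorname{vol}(S^{2n-1}).$$
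*Then the cone over $S$ is a weighted homogeneous complete intersection*
$$\{G_1(x)=Q_1(z),\ \dots,\ G_l(x)=Q_l(z)\}\subset\mathbb A^{n+l}.$$
*The variables $x$ have weight one. The number and weights of the variables $z$, and the number and degrees of the equations, are at most $C(\theta)$.*

*In algebraic terms, let $V$ be a Fano manifold of dimension $n-1$, Picard number one and index $I$. If $n\ge C(\theta)$ and*
$$\min\{\delta(V),1\}^n\cdot I\cdot(-K_V)^{n-1}\ge\theta n^n,$$
*then $V$ is a weighted complete intersection of this form.*

Thus one finite list of types describes this part of the moduli in all large dimensions (Corollary 4.9).

The main difficulty is illustrated by $\mathbb C^n/\mu_k$. This cone has density $1/k$ but multiplicity $k^{n-1}$. We must show that a simply connected cone cannot imitate it, and so we have to construct a covering space from a volume bound. There are three steps.

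1. A lower bound for the Bergman kernel, with constants independent of $n$, gives a definite proportion of the Euclidean number of functions in suitable bounded degrees (Theorem 3.4).
2. Chains of minimal rational curves define isomorphisms between tangent spaces which nearly preserve the leading terms of these functions. The isomorphisms therefore fall into finitely many clusters for the rank metric. The clusters form a covering space, and its triviality gives $I\ge n-O(1)$ (Theorem 4.7).
3. The coordinate ring is then free of bounded rank over a polynomial ring, and a theorem of Ananyan–Hochster [AH] finishes the proof.

The first step follows the peak section strategy of Tian, Donaldson–Sun [DS] and Liu–Székelyhidi [LS]. We replace their compactness arguments by Ni's entropy formula [Ni], using heat kernel measures in the spirit of [HN, Ba]. Our estimate for rational curves rests on the weighted blow-up of [LM]. Covers defined by chains of curves were studied by Kollár [Ko2]. The last step adapts an argument of Erman–Sam–Snowden [ESS] for Hartshorne's conjecture in bounded degree.

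We expect the assumptions of regularity and $b_2=0$ to be unnecessary, but we do not prove this (Conjecture 5.1).

## 2. Preparation

### 2.1. Kähler cones

See [BG] for background. Let $X$ be a Kähler cone of complex dimension $n\ge3$, with vertex $o$, radial function $r$ and smooth compact link $S$. Put $X^\circ=X\setminus\{o\}$. We always assume $\operatorname{Ric}_X\ge0$, which means $\operatorname{Ric}_S\ge2n-2$. The *volume density* is $\vartheta=\operatorname{vol}(S)/\operatorname{vol}(S^{2n-1})$, so that
$$d\mu=\vartheta^{-1}\pi^{-n}e^{-r^2}\,d\mathrm{vol}$$
is a probability measure.

The cone is a normal affine variety. The holomorphic functions in $L^2(\mu)$ have an orthonormal basis $\{\psi_a\}$ of homogeneous functions. The *Bergman kernel* is
$$\mathcal B(x)=\sum_a|\psi_a(x)|^2=\sup_\psi\frac{|\psi(x)|^2}{\|\psi\|_\mu^2}.$$
On $\mathbb C^n$ it equals $e^{r^2}$.

### 2.2. Regular cones

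Let $V$ be a Fano manifold of dimension $m=n-1$ with $\operatorname{Pic}V=\mathbb ZH$ and $-K_V=IH$. Set
$$R_i=H^0(V,iH),\qquad R=\bigoplus_{i\ge0}R_i,\qquad X=\operatorname{Spec}R.$$
Since $V$ is simply connected and $H$ is primitive, $X^\circ$ is simply connected.

A Kähler form $\omega\in2\pi c_1(V)$ with $\operatorname{Ric}\omega\ge\beta\omega$, where $0<\beta\le1$, gives a cone metric on $X$ with $\operatorname{Ric}\ge0$. For this metric, elements of $R_i$ grow like $r^{wi}$, and
$$w=\frac n{\beta I},\qquad \vartheta=\frac{\beta I}{n}\cdot\frac{\beta^m(-K_V)^m}{n^m}.\tag{2.1}$$
Every $S$ in the Main Theorem arises in this way. By [BBJ, CRZ], the supremum of the possible $\beta$ is $\min\{\delta(V),1\}$. So the two forms of the Main Theorem are equivalent, up to replacing $\theta$ by $\theta/2$.

The inequality $\beta\le\delta(V)$ says that every divisorial valuation $v$, with log discrepancy $A(v)$, satisfies
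$$\beta\int_0^\infty\operatorname{vol}(-K_V-tv)\,dt\le A(v)(-K_V)^m.\tag{2.2}$$
Both factors in (2.1) are at most one, by the Kobayashi–Ochiai bound $I\le n$ and by [Fu, Zh]. Hence $\vartheta\ge\theta$ implies
$$\beta I\ge\theta n,\qquad\beta^m(-K_V)^m\ge\theta n^m.\tag{2.3}$$

We use Bézout's inequality in the following form. For an ample divisor $A$, the $A$-degrees of the irreducible components of any intersection of members of $|A|$ add up to at most $A^m$.

### 2.3. Lines

Fix an irreducible covering family of rational curves on $V$ of minimal degree. Its general member is an immersed curve with normal bundle
$$\mathcal O(1)^{d-2}\oplus\mathcal O^{c},$$
where $d=n-c$ is its anticanonical degree [Ko1, IV.2]. We call the immersed members with this normal bundle *lines*. Put
$$k=H\cdot(\text{line}),\qquad L=H/k.$$
Then $d=kI$ and $-K_V=dL$. It is not yet known that $k=1$.

The evaluation map of the universal family of lines is smooth. The lines through a general point sweep out a locus of dimension $m-c$. The following is standard (cf. [Ko1, IV.4]).

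**Lemma 2.1.** *Two general points of $V$ are joined by a chain of at most $c+1$ lines.*

*Proof.* Let $Z_i$ be the closure of the set reached from a general point $x$ by at most $i$ lines. As $\dim Z_1=m-c$, it suffices to exclude $\dim Z_i=\dim Z_{i+1}<m$.

In that case take a component $Z$ of $Z_i$ of maximal dimension. By smoothness of the evaluation map, each component of the family of lines with a marked point in $Z$ dominates $Z$. The closure of the locus it sweeps out is irreducible, contains $Z$ and lies in $Z_{i+1}$, so it equals $Z$. Thus every line meeting $Z$ lies in $Z$. Following a chain backwards shows $x\in Z$.

Such subvarieties therefore cover a dense subset of $V$, and a subfamily of them sweeps out a divisor $D$. By smoothness again, every line meeting $D$ lies in $D$. This is impossible, because $D$ is ample. ∎

## 3. Holomorphic functions of bounded growth

In this section $X$ is any cone as in §2.1, possibly irregular. The letter $C$ denotes an absolute constant, and $T=1/4$.

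### 3.1. Entropy

Let $p_t(x,y)$ be the heat kernel of $\partial_t=\Delta$. Fix $x\in X^\circ$ and put
$$s=r(x)^2,\qquad d\nu_t=p_t(x,\cdot)\,d\mathrm{vol},\qquad\varphi_t=\log\frac{p_t(x,\cdot)}{p_t(o,\cdot)}.$$
Since $p_t(o,\cdot)=\vartheta^{-1}(4\pi t)^{-n}e^{-r^2/4t}$, we have
$$\nu_T=e^{\varphi_T}\mu,\qquad \nabla^2\log p_t(x,\cdot)=\nabla^2\varphi_t-\frac{\mathrm{Id}}{2t}.\tag{3.1}$$

*Remark 3.1.* The cone is an $\mathrm{RCD}(0,2n)$ space [Ke], so the Li–Yau estimates and the Cheeger–Yau lower bound hold (cf. [JLZ]). In particular $\varphi_T$ is bounded below by an affine function of $r$, and above by a quadratic one. Brownian motion does not hit $o$.

The integrations by parts below are justified as follows. For time in a compact subset of $(0,T]$, the functions $\log p$, $f$, $g$ and $G$ that we use are bounded near $o$. Rescaled interior estimates bound their derivatives of order $a$ by $O(r^{-a})$. The integrands are then $O(r^{-4})$ and the boundary integrands $O(r^{-3})$, which is harmless as $n\ge3$. At infinity the geometry is bounded. The Gaussian bounds, the local gradient estimate [SZ] and interior estimates show that the derivatives grow at most polynomially. These qualitative bounds depend on $X$, but they do not enter our constants.

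Define
$$N(t)=-\int\log p_t(x,\cdot)\,d\nu_t-n\log(4\pi t)-n,\qquad\mathcal E(t)=\int\varphi_t\,d\nu_t.$$
From $\int r^2d\nu_t=s+4nt$ we get
$$\mathcal E(t)=\frac s{4t}+\log\vartheta-N(t).\tag{3.2}$$
We have $N(0+)=0$. By scaling, $\mathcal E(t)\to0$ as $t\to\infty$, so $N(\infty)=\log\vartheta$. Ni's formula [Ni] reads
$$(tN)''=-2t\int\bigl(|\nabla^2\varphi_t|^2+\operatorname{Ric}(\nabla\log p_t,\nabla\log p_t)\bigr)d\nu_t.$$
So both $N$ and $(tN)'$ decrease from $0$ to $\log\vartheta$. Writing $\sigma(t)=-tN'(t)\ge0$, we obtain
$$s+\log\vartheta\le\mathcal E(T)\le s,\tag{3.3}$$
$$\int_0^\infty\sigma(t)\frac{dt}t=\log\frac1\vartheta,\qquad\int_0^\infty 2t\int|\nabla^2\varphi_t|^2d\nu_t\,dt\le\log\frac1\vartheta.\tag{3.4}$$

**Lemma 3.2.** *A holomorphic function $\psi\in L^2(\mu)$ satisfies $|\psi(x)|^2\le e^s\|\psi\|_\mu^2$. If $\psi$ is homogeneous of growth $r^\lambda$, then also $|\nabla\psi(x)|^2\le2\lambda e^s\|\psi\|_\mu^2$.*

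*Proof.* We may assume that $\psi$ is a finite sum of homogeneous functions. Let $u$ be $\log|\psi|^2$ or $\log|\nabla\psi|^2$. Both are subharmonic, the second because $\operatorname{Ric}\ge0$. Jensen's inequality gives
$$u(x)\le\int u\,d\nu_T\le\mathcal E(T)+\log\int e^u\,d\mu.$$
Now use (3.3), and $\|\nabla\psi\|_\mu^2=2\lambda\|\psi\|_\mu^2$ in the homogeneous case. ∎

Let $\varepsilon>0$ be smaller than an absolute constant, and put $\eta=\varepsilon^3$. Call $x$ *good* if
$$\sigma(T)\le\varepsilon,\qquad\int_{\eta/2}^Tt\int|\nabla^2\varphi_t|^2d\nu_t\,dt\le\varepsilon.\tag{3.5}$$
Moving $x$ along its ray amounts to rescaling time. By (3.4) and Fubini's theorem, on each ray the values of $s$ that are not good have $ds/s$-measure at most $C\varepsilon^{-1}\log(1/\varepsilon)\log(1/\vartheta)$.

Fix a good point $x$. For $0\le\tau\le T$ put $f(\tau,\cdot)=e^{(T-\tau)\Delta}\varphi_T$. Then $(\partial_\tau+\Delta)f=0$ and $f(0,x)=\mathcal E(T)$.

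We have $\mathcal E'=-\int|\nabla\varphi_t|^2d\nu_t$, so (3.2) gives
$$\int|\nabla\varphi_T|^2d\nu_T=4(s-\sigma(T)).$$
The radial derivative of $f(0,\cdot)$ at $x$ is the derivative of $\mathcal E(T)$ as $x$ moves along its ray. Along the ray $\mathcal E$ depends only on $s/t$, so this derivative is $2(s-\sigma(T))/\sqrt s$. Bochner's formula now gives
$$2\int_0^T\!\!\int|\nabla^2f|^2d\nu_\tau\,d\tau\le\int|\nabla\varphi_T|^2d\nu_T-|\nabla f(0,x)|^2\le4\sigma(T)\le4\varepsilon.\tag{3.6}$$

### 3.2. An almost parallel section

For $a\in[0,1]$, consider on the trivial line bundle the time-dependent unitary connection
$$D=d+iA,\qquad iA=\frac a2(\bar\partial f-\partial f).$$
Its curvature $F=dA$ satisfies $|F|\le C|\nabla^2f|$. By the Kähler identities, $A$ is coclosed and $\partial_\tau A=d^*F$. For a section $G$ one has
$$\Delta_DD_jG=D_j\Delta_DG+R_{jl}D_lG+2iF_{lj}D_lG-i(d^*F)_jG.\tag{3.7}$$

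Let $q$ solve $\partial_\tau q=\Delta_Dq$ with initial value the Dirac mass at $x$, and put $g=q/p_\tau(x,\cdot)$. By the Feynman–Kac–Itô formula, $g$ is the expected parallel transport along a Brownian bridge. Hence $|g|\le1$, and $g$ depends continuously on $a$. If $(\partial_\tau+\Delta_D)G=0$ and $G$ grows at most exponentially in $r$, then
$$G(0,x)=\int G(\tau)\,\overline{g(\tau)}\,d\nu_\tau.\tag{3.8}$$
Put $M(\tau)=\int|g|^2d\nu_\tau$ and $E(\tau)=\int|Dg|^2d\nu_\tau$. Then $M'=-2E$.

**Proposition 3.3.** *For $a=1$ we have $1-M(T)+E(T)\le C\varepsilon$.*

*Proof.* We prove the inequality for every $a$ such that $M(T)\ge1/2$. This suffices, since $M(T)$ is continuous in $a$ and equals $1$ at $a=0$.

*Step 1: small times.* Let $G$ solve $(\partial_\tau+\Delta_D)G=0$ with $G(T)=g(T)$. Then
$$|G|\le1,\qquad G(0,x)=M(T)\ge\tfrac12,\qquad\int_0^T\!\!\int|DG|^2d\nu_\tau\,d\tau\le\tfrac12.$$
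Choose $\tau_1\in[T/2,T]$ with $\int|DG|^2d\nu_{\tau_1}\le4$. In the equation for $DG$, the term $\partial_\tau A$ cancels the last term of (3.7). Hence, in the weak sense,
$$(\partial_\tau+\Delta)|DG|\ge-2|F||DG|.$$
Along Brownian motion started at $x$, the process $|DG|+2\int_0^\tau|F||DG|$ is therefore a nonnegative submartingale. By (3.6), its expectation at time $\tau_1$ is at most $C$. So $|DG|$ reaches a value $\Lambda$ before time $T/2$ with probability at most $C/\Lambda$.

Let $Z_\tau$ be the value of $G$ along the path, transported back to $x$. It is a martingale bounded by $1$, with quadratic variation $2|DG|^2d\tau$. Stop it when $|DG|$ reaches $\Lambda=1/\varepsilon$. This gives
$$\mathbb E|Z_\eta-Z_0|^2\le2\Lambda^2\eta+C/\Lambda\le C\varepsilon.$$
Thus $\int|G(\eta)|^2d\nu_\eta\le M(T)^2+C\varepsilon$. By (3.8) and the Cauchy–Schwarz inequality,
$$1-M(\eta)\le C\varepsilon.\tag{3.9}$$

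*Step 2: a differential inequality.* All integrals and norms in this step are taken with respect to $\nu_\tau$. Put $u=\log p_\tau(x,\cdot)$ and
$$B=\int\bigl(|D^2g|^2+\operatorname{Ric}(Dg,\overline{Dg})\bigr),\qquad Q^2=\int|Dg|^4,\qquad h=\|\nabla^2\varphi_\tau\|_2+\|F\|_2.$$
We have $\partial_\tau g=\Delta_Dg+2D_{\nabla u}g$. By (3.7),
$$(\partial_\tau-\Delta_D-2D_{\nabla u})D_jg=-R_{jl}D_lg+2u_{jl}D_lg-2iF_{lj}D_lg+2i(d_\nu^*F)_jg,$$
where $d_\nu^*$ is the adjoint of $d$ for $\nu_\tau$. Pair this with $Dg$ and integrate.

The skew part of $D^2g$ is a multiple of $Fg$. After integration by parts, the last term is therefore bounded by $C\int(|F||Dg|^2+|F|^2)$. Using (3.1), we get
$$E'\le-2B-\frac{2E}\tau+C(hQ+h^2).\tag{3.10}$$
The same commutation, applied to the symmetric operator $\mathcal L=\Delta_D+D_{\nabla u}$, gives
$$\|\mathcal Lg\|_2^2\le B+\frac E{2\tau}+C(hQ+h^2).$$
Since $|g|\le1$, another integration by parts gives
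$$Q^2=-\operatorname{Re}\int\bar g\,\bigl(|Dg|^2\mathcal Lg+D_{\nabla|Dg|^2}g\bigr)\le Q\bigl(\|\mathcal Lg\|_2+2B^{1/2}\bigr).$$
Therefore $Q^2\le C(B+E/\tau+h^2)$. Young's inequality turns (3.10) into $E'\le-\frac{3E}{2\tau}+Ch^2$, that is,
$$(\tau E)'\le-\tfrac12E+C\tau h^2.\tag{3.11}$$

*Step 3.* By (3.9) there is $\tau_0\in[\eta/2,\eta]$ with $\tau_0E(\tau_0)\le C\varepsilon$. Integrating (3.11) and using (3.5) and (3.6), we find
$$TE(T)+\tfrac12\int_{\tau_0}^TE\,d\tau\le C\varepsilon.$$
Together with (3.9) and $M'=-2E$, this proves the proposition. ∎

### 3.3. The Bergman kernel

**Theorem 3.4.** *We have $\mathcal B\le e^{r^2}$ on $X$. On each ray,*
$$\mathcal B\ge(1-C\sqrt\varepsilon)\,\vartheta\,e^{r^2}$$
*outside a set of values $s=r^2$ of $ds/s$-measure at most $C\varepsilon^{-1}\log(1/\varepsilon)\log(1/\vartheta)$.*

*Proof.* The upper bound is Lemma 3.2. For the lower bound let $x$ be good, and take $a=1$. The function $\psi_0=g(T)e^{\varphi_T/2}$ satisfies
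$$\|\psi_0\|_\mu^2=M(T),\qquad\|\bar\partial\psi_0\|_\mu^2\le CE(T).$$
The manifold $X^\circ$ carries a complete Kähler metric. Moreover $i\partial\bar\partial r^2+\operatorname{Ric}$ is at least twice the Kähler form of the cone. The Hörmander–Demailly estimate [De] thus gives a holomorphic function $\psi$ with $\|\psi-\psi_0\|_\mu\le C\sqrt\varepsilon$. It extends over $o$ by normality, and we may take it to be a finite sum of homogeneous functions.

The section $\Psi=\psi e^{-f/2}$ has $D^{0,1}\Psi=0$. Hence
$$\Delta_D\Psi=-\tfrac12(\Delta f)\Psi=-\partial_\tau\Psi.$$
By Remark 3.1 it grows at most exponentially, so (3.8) applies and yields
$$|\Psi(0,x)-M(T)|\le\|\psi-\psi_0\|_\mu.$$
Thus $|\psi(x)|^2\ge(1-C\sqrt\varepsilon)e^{\mathcal E(T)}$, while $\|\psi\|_\mu\le1+C\sqrt\varepsilon$. We conclude by (3.3). ∎

## 4. Boundedness

We return to the setting of §§2.2–2.3, with $\vartheta\ge\theta$ and $n$ large. From now on, constants and the symbols $O(\cdot)$ and $o(\cdot)$ may depend on $\theta$ and on other quantities declared fixed. They do not otherwise depend on $V$ or $n$.

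### 4.1. The degree of lines

**Proposition 4.1.** *We have $c=O(1)$, $1-\beta=O(1/n)$ and $\theta\le L^m=O(1)$.*

*Proof.* Put $p=d-2$, $c'=c+1$ and $b=1/\beta$. Then $m=p+c'$, and $p\ge\theta n-2$ by (2.3).

Let $v$ be the valuation along a line with weight $1$ in the directions $\mathcal O(1)^p$ and weight $2$ in the directions $\mathcal O^c$. Its log discrepancy is $p+2c$. Counting sections of the graded pieces on $\mathbb P^1$ gives the estimate of Li–Miao ([LM, §4], [LMZ, §2.2]):
$$\operatorname{vol}(L-tv)\ge L^m-\frac{m!}{2^c\,c!\,(p-1)!}\int_0^{\min(t,1)}a^{p-1}(1-a)(t-a)^c\,da.$$
Integrate from $0$ to $t_1=b(1+2c'/p)+1/p$. Since $t_1\ge bA(v)/d+1/p$, inequality (2.2) gives
$$\frac{L^m}p\le\frac{m!}{2^c\,c'!\,(p-1)!}\int_0^1a^{p-1}(1-a)(t_1-a)^{c'}da.$$
Substitute $a=1-u/p$. Then $a^{p-1}\le e^{1-u}$. By Bernoulli's inequality,
$$t_1-a=\frac{2c'}p\Bigl(1+(b-1)\bigl(1+\tfrac p{2c'}\bigr)+\tfrac{1+u}{2c'}\Bigr)\le\frac{2c'}p\,b^{1+p/(2c')}\,e^{(1+u)/(2c')}.$$
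It follows that
$$L^m\le C\binom m{c'}\Bigl(\frac{c'}p\Bigr)^{c'}b^{c'+p/2}.$$
On the other hand, (2.3) gives $L^m\ge\theta b^m(n/d)^m\ge C^{-1}b^m(m/p)^m$. By Stirling's formula,
$$b^{p/2}\le C\binom m{c'}\Bigl(\frac{c'}m\Bigr)^{c'}\Bigl(\frac pm\Bigr)^p\le C\sqrt{\frac m{pc'}}.$$
As $b\ge1$ and $m/p$ is bounded, both $c'$ and $b^p$ are bounded. Finally $\theta\le L^m\le(bn/d)^m=O(1)$. ∎

In particular $k\le1/\theta$ and $w=k(1+O(1/n))$. Note also that $w\ge1$.

### 4.2. The Hilbert function

**Proposition 4.2.**

1. *For $0<t<1$ we have $\sum_i\dim R_i\,t^{wi}\le(1-t)^{-n}$.*
2. *There is a bounded $i_0>0$ such that $|i_0H|$ is base point free.*
3. *For each fixed $j_0$ and all large $n$, there is $j=ki\ge j_0$, bounded in terms of $\theta$ and $j_0$, with*
$$\dim R_i\ge\frac\theta{10}\cdot\frac{n^j}{j!}.\tag{4.1}$$

*Proof.* For (1), integrate the upper bound of Theorem 3.4 against $\mu$ after dilating by $\sqrt t$.

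Put $\lambda_i=wi$. Along a ray, write $\mathcal B=\sum_i\mathcal B_i\,s^{\lambda_i}$, with functions $\mathcal B_i\ge0$ on $S$. The upper bound at $1$ and at $2s$ shows that, for $s\ge1$,
$$\sum_{\lambda_i\le2j_0}\mathcal B_is^{\lambda_i}\le e\,s^{2j_0},\qquad\sum_{\lambda_i>\Lambda}\mathcal B_is^{\lambda_i}\le2^{-\Lambda}e^{2s}.$$
Choose $s_0$ so that $e\,s^{2j_0}+1<\theta e^s/4$ for $s\ge s_0$. By Theorem 3.4 there is a bounded $s_1$ such that, on each ray, $\mathcal B\ge\frac23\theta e^s$ on three quarters of $[s_0,s_1]$, measured by $ds/s$. Choose $\Lambda$ with $2^{-\Lambda}e^{2s_1}\le1$.

On each ray, some $\mathcal B_i$ with $0<\lambda_i\le\Lambda$ is nonzero. Taking $j_0=1$ and $i_0=\lceil\Lambda\rceil!$ gives (2).

Let $\kappa_i$ be the mean of $\mathcal B_i$ over $S$. For some $s\in[s_0,s_1]$ we have $\sum\kappa_is^{\lambda_i}\ge\theta e^s/2$. The function $\lambda\mapsto s^\lambda/\Gamma(\lambda+1)$ is unimodal and at most $e^s$, and the $\lambda_i$ are at least $1$ apart. Hence
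$$\sum_i \frac{s^{\lambda_i}}{\Gamma(\lambda_i+1)}\le2e^s.$$
So $\kappa_i\Gamma(\lambda_i+1)\ge\theta/8$ for some $\lambda_i\in(2j_0,\Lambda]$. Now (3) follows from $\dim R_i=\kappa_i\Gamma(n+\lambda_i)/\Gamma(n)$ and $\lambda_i=ki+O(1/n)$. ∎

It will be essential that the constant in (4.1) does not depend on $j_0$.

### 4.3. Few functions vanish to excess order

**Proposition 4.3.** *Fix $j=ki$. For a general point $q\in V$, the space*
$$E_q=\{\psi\in R_i:\operatorname{ord}_q\psi>j\}$$
*has dimension $o(n^j)$.*

*Proof.* Suppose that $\dim E_q\ge C^{-1}n^j$ along a sequence with $n\to\infty$. Elements of $E_q$ vanish on all lines through $q$. So the base locus of $E_q$ has a component $Z\ni q$ of codimension $b$, with $1\le b\le c$. We estimate its degree in two ways.

*Lower bound.* Since $q$ is general, $Z$ is a general member of a covering family. Resolve this family and slice its base. We get a smooth proper family over a $b$-dimensional base, one of whose fibres resolves $Z$. The map from its total space to $V$ is étale at the generic point of that fibre.

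The fibre has trivial normal bundle. Counting conditions along it, as in [LM, §3], gives
$$\operatorname{vol}(L-t\operatorname{ord}_Z)\ge L^m-\binom mb t^b\,(L^{m-b}\cdot Z).$$
Integrate up to $t=2b/(\beta d)$ and apply (2.2). Since $mt$ is bounded, we obtain
$$L^{m-b}\cdot Z\ge C^{-1}.\tag{4.2}$$

*Upper bound.* Let $\psi_a$ be an orthonormal basis of $E_q$, let $\lambda=wi$, and put $\rho=\sum|\psi_a|^2/r^{2\lambda}$. The mean of $\rho$ on $S$ is $\dim E_q\cdot\Gamma(n)/\Gamma(n+\lambda)$, which is at least a constant $\rho_0>0$.

By Lemma 3.2, on $S$ both $\rho$ and $\sum|\partial_v\psi_a|^2$ are bounded, uniformly in the unit vector $v$. Thus $\sqrt\rho$ has bounded Lipschitz constant. By Lichnerowicz's theorem the first eigenvalue of $S$ is at least $2n-1$. Hence $\rho\ge\rho_0/2$ outside a set of relative volume $O(1/n)$.

With $dd^c=\frac i{2\pi}\partial\bar\partial$, consider the forms on $V$
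$$\chi=dd^c\log r^{2\lambda},\qquad\chi_\eta=dd^c\log\Bigl(\sum|\psi_a|^2+\eta r^{2\lambda}\Bigr).$$
For $\eta>0$ they are smooth, semipositive and represent $jL$. The form $\chi_0$ is defined off the base locus. Computing on horizontal vectors at $r=1$,
$$\chi_\eta=\frac{\Theta+\eta\chi}{\rho+\eta}-\frac\Xi{(\rho+\eta)^2},$$
where $\Theta=\frac i{2\pi}\sum\partial\psi_a\wedge\overline{\partial\psi_a}$ and $\Xi=\frac i{2\pi}\partial\rho\wedge\bar\partial\rho$ both lie between $0$ and $C\chi$.

For $0<\eta\le1$ we therefore have $\chi_\eta\le C\eta^{-1}\chi$ everywhere. On $\{\rho\ge\rho_0/2\}$ we have $\chi_0\le C\chi$ and $\chi_\eta\le\chi_0+C\eta\chi$. Splitting $\int\chi_\eta^b\chi^{m-b}=(jL)^m$ over this set and its complement gives
$$\int_{\{\rho>0\}}\chi_0^b\,\chi^{m-b}\ge\bigl(1-C\eta-C\eta^{-b}/n\bigr)(jL)^m.$$
The left side is the degree of the moving part of the intersection of $b$ general members of $|E_q|$. The variety $Z$ is a further component of that intersection. Let $n\to\infty$ and then $\eta\to0$. Bézout's inequality gives $L^{m-b}\cdot Z=o(1)$, which contradicts (4.2). ∎

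### 4.4. A lemma in linear algebra

The next lemma is an analogue, for the rank metric, of the fact that a large finite group has few invariants. In §§4.4–4.5 the letter $r$ denotes an integer.

**Lemma 4.4.** *For each $\kappa>0$ there is an integer $r\ge2$ such that, for each $\eta\in(0,1)$, there is $j_0$ with the following property. Fix $j\ge j_0$. Let $g_1,\dots,g_r\colon W\to W'$ be isomorphisms of $n$-dimensional vector spaces with*
$$\operatorname{rank}(g_a-tg_b)\ge\eta n\qquad(a\ne b,\ t\in\mathbb C),$$
*and let $W_0\subset W$ have bounded codimension. For large $n$, the space of forms $P$ of degree $j$ on $W'$ such that*
$$P\circ g_1=\dots=P\circ g_r\quad\text{on }W_0$$
*has dimension less than $\kappa n^j/j!$.*

*Proof.* Put $N=\lfloor\eta n/(2r)\rfloor$. We choose $v_1,\dots,v_N\in W$ inductively. Let $F_l$ be the span of all $g_av_{l'}$ with $l'\le l$. The induced maps $g_a\colon W\to W'/F_{l-1}$ have rank at least two and are pairwise non-proportional. So for general $v_l$, the vectors $g_1v_l,\dots,g_rv_l$ are pairwise linearly independent modulo $F_{l-1}$.

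Choose a basis of $W'$ adapted to the flag $F_1\subset\dots\subset F_N$. Say that a basis vector has *level* $l$ if it first appears in $F_l$. Each of these levels has at most $r$ basis vectors. Give the remaining ones level $N+1$. Use a monomial order on $\operatorname{Sym}W'$ which first compares total levels.

For a set $\Sigma\subset\{1,\dots,N\}$ of size $r-1$, put $v_\Sigma=\prod_{l\in\Sigma}v_l$. The images of $g_1v_\Sigma,\dots,g_rv_\Sigma$ in $\bigotimes_{l\in\Sigma}F_l/F_{l-1}$ are linearly independent. Indeed, given $a$, we can use one tensor factor for each $b\neq a$, and on it a functional that kills $g_bv_l$ but not $g_av_l$. Hence the span of the $g_av_\Sigma$ has $r$ distinct leading monomials. Each contains exactly one variable of each level $l\in\Sigma$.

Put
$$u=\frac1{r^{r-1}(r-1)!},\qquad M=\Bigl\lceil\frac1{u\sqrt r}\Bigr\rceil,\qquad\nu=\Bigl\lfloor\frac n{rj}\Bigr\rfloor.$$
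For $j\ge3M/\eta$ we can choose $M$ disjoint blocks of $\nu$ levels in $\{1,\dots,N\}$. Let $J\subset\operatorname{Sym}W$ be the ideal generated by the $v_\Sigma$ with $\Sigma$ contained in a block, and let $J'=\sum_ag_aJ$. Then
$$\dim J_j\le M\binom\nu{r-1}\dim\operatorname{Sym}^{j-r+1}W\le\Bigl(\frac2{\sqrt r}+o(1)\Bigr)\frac{n^j}{j!}.$$

To bound the codimension of $J'_j$, form a monomial from $j$ independent uniformly chosen variables. Its distribution is uniform up to $o(1)$. For each block, consider the following event: exactly $r-1$ of the chosen variables have level in the block, and their product is one of the $r\binom\nu{r-1}$ leading monomials found above. If any of these events occurs, the monomial lies in the initial ideal of $J'$.

A block has at most $n/j$ variables. As $n\to\infty$ and then $j\to\infty$, the numbers of chosen variables in the $M$ blocks are approximated by independent Poisson variables of mean at most $1$. So the $M$ events become independent, each with probability at least $ru/e$. For $j\ge j_0$ and large $n$, it follows that
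$$\operatorname{codim}J'_j\le2e^{-\sqrt r/e}\,\frac{n^j}{j!}.$$

View $P$ as a functional on $\operatorname{Sym}^jW'$. It takes the same value on $g_ay$ and $g_1y$ for $y\in\operatorname{Sym}^jW_0$, and $\operatorname{Sym}^jW_0$ has codimension $O(n^{j-1})$. The space of such $P$ therefore has dimension at most
$$\dim J_j+\operatorname{codim}J'_j+O(n^{j-1}).$$
It remains to choose $r$ with $2/\sqrt r+2e^{-\sqrt r/e}<\kappa$. ∎

### 4.5. Transport along chains

The quotient $\mathcal A=TX^\circ/\mathbb G_m$ is the Atiyah bundle of $H$. Its pull-back to a line contains the Atiyah bundle $\mathcal O(1)^2$ of $\mathcal O(k)$, with quotient the normal bundle. This extension splits, so the pull-back is isomorphic to
$$\mathcal O(1)^{n-c}\oplus\mathcal O^c.$$

A *plane* is a morphism $\iota\colon\mathbb C^2\setminus0\to X^\circ$ which lifts a parametrized line and satisfies $\iota(tz)=t^k\cdot\iota(z)$, together with a choice of such an isomorphism. It determines a frame $e_1,\dots,e_n$ of $\iota^*TX^\circ$. As vectors in $\mathcal A$, these satisfy
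$$e_a(tz)=t^{-1}e_a(z)\quad(a\le n-c),\qquad e_a(tz)=e_a(z)\quad(a>n-c).\tag{4.3}$$

A *step* is a plane with two points $z,z'\in\mathbb C^2\setminus0$, possibly equal. Its *transport* is the isomorphism $T_{\iota(z)}X\to T_{\iota(z')}X$ sending $e_a(z)$ to $e_a(z')$.

Fix a general point $x_0\in X^\circ$. Let $\mathcal C$ be the space of chains of $c+2$ consecutive steps starting at $x_0$. It is a reduced scheme of finite type. Let $\mathcal C'$ be the space of chains of $c+1$ steps. We regard it as a subspace of $\mathcal C$ by appending a step with $z=z'$ on the last plane. By Lemma 2.1, the endpoint map $\mathcal C'\to X^\circ$ is dominant.

A chain $\gamma$ ending at $q$ has a transport $g_\gamma\colon T_{x_0}X\to T_qX$. For a function $\psi$ of order at least $j$ at $q$, write $\operatorname{in}_q\psi$ for its Taylor term of degree $j$.

**Lemma 4.5.** *Fix $j=ki$. For each $\gamma\in\mathcal C$ ending at $q$, there are subspaces $U_\gamma\subset R_i$ of codimension $O(n^{j-1})$ and $W_\gamma\subset T_{x_0}X$ of codimension at most $c(c+2)$ with the following property. Every $\psi\in U_\gamma$ has order at least $j$ at $x_0$ and at $q$, and*
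$$(\operatorname{in}_q\psi)\circ g_\gamma=\operatorname{in}_{x_0}\psi\quad\text{on }W_\gamma.$$

*Proof.* Let $U_\gamma$ consist of the functions vanishing to order at least $j$ along every plane of $\gamma$. A line with normal bundle $\mathcal N$ imposes at most
$$\sum_{a<j}h^0\bigl(\mathbb P^1,\operatorname{Sym}^a\mathcal N^*\otimes\mathcal O(j)\bigr)=O(n^{j-1})$$
conditions.

Along a plane, evaluate the Taylor term of degree $j$ on $j$ of the vectors $e_1(z),\dots,e_{n-c}(z)$. By (4.3), the result is a holomorphic function of $z$, homogeneous of degree $ki-j=0$. It is therefore constant. Let $W_\gamma$ consist of the vectors whose transport lies in the span of $e_1,\dots,e_{n-c}$ at every step. ∎

Suppose that $j$ satisfies (4.1), that $q$ is general, and that $\gamma_1,\dots,\gamma_r$ are boundedly many chains ending at $q$. By Lemma 4.5 and Proposition 4.3,
$$\dim\operatorname{in}_q\Bigl(\bigcap_aU_{\gamma_a}\Bigr)\ge\frac\theta{20}\cdot\frac{n^j}{j!}.\tag{4.4}$$
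For every $P$ in this space, the forms $P\circ g_{\gamma_a}$ agree on $\bigcap_aW_{\gamma_a}$.

Let $\mathcal T_q$ be the set of transports of chains in $\mathcal C$ ending at $q$. Give it the metric
$$\operatorname{dist}(g,g')=\operatorname{rank}(g-g')/n.$$

**Proposition 4.6.** *For large $n$ there is $\eta\in(0,1/2)$ such that, for general $q$, the relation $\operatorname{dist}(g,g')\le\eta$ is an equivalence relation on $\mathcal T_q$ with finitely many classes.*

*Proof.* Take $r$ from Lemma 4.4 with $\kappa=\theta/20$. Choose a bounded $j_1\ge1$ satisfying (4.1), and put $\eta_0=\theta/(40j_1)$.

We claim that for each fixed $\eta\le\eta_0$ and large $n$, at most $rj_1$ elements of $\mathcal T_q$ can be at mutual distance at least $\eta$.

Choose a maximal collection $\{g_a\}\subset\mathcal T_q$ with $\operatorname{rank}(g_a-tg_b)\ge\eta n/2$ for all $a\ne b$ and all $t$. By Proposition 4.2(3), estimate (4.4) holds in some bounded degree large enough for Lemma 4.4. So the collection has fewer than $r$ elements.

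Every $g\in\mathcal T_q$ satisfies $\operatorname{dist}(g,tg_a)<\eta/2$ for some $a$ and $t$. Apply (4.4) in degree $j_1$ to $g$ and $g_a$. On a subspace of codimension at most $\eta n$, all the resulting forms $P$ satisfy
$$P\circ g_a=P\circ g=t^{j_1}P\circ g_a.$$
The forms vanishing on a given subspace of that codimension span at most $(\eta j_1+o(1))n^{j_1}/j_1!$ dimensions. So (4.4) forces $t^{j_1}=1$. Hence $\mathcal T_q$ is covered by $rj_1$ open balls of radius $\eta/2$, and the claim follows.

Apply the claim to $\eta_l=10^{-l}\eta_0$ for $0\le l\le rj_1$. The largest size of an $\eta_l$-separated subset of $\mathcal T_q$ is constant for general $q$, by constructibility. It is nondecreasing in $l$ and lies between $1$ and $rj_1$. So it is the same for some $l$ and $l+1$.

Every element of $\mathcal T_q$ is then within $\eta_l/10$ of a fixed largest $\eta_l$-separated subset. Thus each distance in $\mathcal T_q$ is either less than $\eta_l/5$ or greater than $4\eta_l/5$. Take $\eta=\eta_l/2$. ∎

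### 4.6. The index

**Theorem 4.7.** *For large $n$ we have $k=1$. Hence $I=n-c\ge n-O(1)$.*

*Proof.* We turn the equivalence classes of Proposition 4.6 into a cover of $X^\circ$.

Over a dense open set $X^0\subset X^\circ$, the connected components of the fibres of $\mathcal C\to X^\circ$ form a finite étale cover. The classes in a fibre are closed and finite in number, so each is a union of connected components. The equivalence relation is constructible. After shrinking $X^0$, the classes therefore form a finite étale cover $Y\to X^0$, with a morphism $\mathcal C|_{X^0}\to Y$.

Let $Y'$ be the union of the components of $Y$ dominated by $\mathcal C'$. Shrink $X^0$ so that the image of $\mathcal C'|_{X^0}$ is exactly $Y'$.

*The cover $Y'$ splits over every plane $\iota$ meeting $X^0$.* Fix $z\in\iota^{-1}(X^0)$. Any point of $Y'$ over $\iota(z)$ is represented by a chain $\gamma\in\mathcal C'$. Append the step $(\iota,z,z')$ to $\gamma$ and let $z'$ vary. This gives a section of $\iota^*Y$ over the connected set $\iota^{-1}(X^0)$. At $z'=z$ the transport is $g_\gamma$. So the section passes through the given point, and it stays in $Y'$.

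*The cover $Y'$ is trivial.* Let $D\subset X^\circ$ be a prime divisor. Either $D$ is the cone over an ample divisor, or it dominates $V$. In both cases a general plane meets $D$. The evaluation map of the family of planes is smooth, so a general plane meets $D$ transversally at a general point of $D$.

By the splitting just proved, $Y'$ is unramified along $D$. By purity of the branch locus, it extends to a finite étale cover of $X^\circ$. This cover is trivial because $X^\circ$ is simply connected.

Now take $\gamma\in\mathcal C'$ ending in $X^0$, with last step $(\iota,z,z')$. For $t\in\mathbb G_m$, let $\gamma_t$ be obtained by replacing $z'$ with $tz'$. The chains $\gamma_t$ ending in $X^0$ form an irreducible family, so they map to a single sheet of $Y'$.

If $\zeta^k=1$, then $\gamma_\zeta$ and $\gamma$ have the same endpoint. They therefore lie in the same class, and $\operatorname{dist}(g_{\gamma_\zeta},g_\gamma)<1/2$. For $\zeta\ne1$, however, (4.3) gives
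$$\operatorname{rank}(g_{\gamma_\zeta}-g_\gamma)=n-c.$$
Hence $k=1$. ∎

### 4.7. Complete intersections

We now have $L=H$, so $H^m$ is a bounded positive integer. By Kodaira vanishing, $R$ is Cohen–Macaulay and its Hilbert series is $h(t)/(1-t)^n$, where $h$ is a polynomial of degree $n-I=c$. Proposition 4.2(1) gives
$$0\le h(t^w)\le\Bigl(\frac{1-t^w}{1-t}\Bigr)^n\le w^n=O(1)\qquad(0<t<1).$$
So the coefficients of $h$ are bounded. In particular $\dim R_1=n+O(1)$.

**Proposition 4.8.** *The base locus of $|H|$ has bounded dimension.*

*Proof.* Let $E_{x_0}\subset R_1$ be the space of sections of order at least two at $x_0$. By Lemma 4.5 with $j=1$, the $1$-jets of $E_{x_0}$ at a general point span a space of bounded dimension. So the image of the rational map given by $|E_{x_0}|$ has bounded dimension. By Bézout's inequality its degree is at most $H^m$. The image is nondegenerate, hence $\dim E_{x_0}=O(1)$.

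It follows that the image of the map given by $|H|$ has dimension at least $m-a$, for a bounded integer $a\ge0$. Resolve the base ideal and write $\pi^*H=M+B$, with $M$ base point free and $B$ the fixed part. Then $M^{m-l}(\pi^*H)^l\ge1$ for $a\le l\le m$. For $0\le t\le1-a/m$ we get
$$\operatorname{vol}(\pi^*H-tB)=\bigl((1-t)\pi^*H+tM\bigr)^m\ge\sum_{l\ge a}\binom ml(1-t)^lt^{m-l}\ge\frac12.\tag{4.5}$$
The last inequality holds because a binomial distribution with integer mean $a$ has median $a$.

Let $Z$ be a component of the base locus, of dimension $y$. Put $D=H^m$ and $\epsilon=1/(4D)$. At a general point of $Z$, take the monomial valuation $v$ with weight $1$ on $m-y$ local equations of $Z$, and weight $1-\epsilon$ on the remaining coordinates. Then $A(v)=m-\epsilon y$.

We have $v\ge1$ on $R_1$, so (4.5) gives $\operatorname{vol}(H-tv)\ge1/2$ for $t\le1-a/m$. Counting monomials gives
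$$\operatorname{vol}(H-tv)\ge D-(t/t_0)^m,\qquad t_0=(1-\epsilon)^{y/m}.$$
Use the second bound up to $t_0$ and the first beyond it. By (2.2) and Proposition 4.1,
$$t_0D+\frac{1-t_0}2\le\Bigl(1-\frac{\epsilon y}m\Bigr)D+O(1/n).$$
Since $1-t_0\le\frac ym\cdot\frac\epsilon{1-\epsilon}$, this yields
$$\epsilon y\Bigl(D-\frac{D-1/2}{1-\epsilon}\Bigr)\le O(1).$$
The bracket is at least $1/4$. So $y$ is bounded. ∎

We use the following theorem of Ananyan–Hochster [AH]. *Any $N$ forms of degree at most $N$ in a polynomial ring lie in a subalgebra generated by a regular sequence of forms of degree at most $N$, whose length is bounded in terms of $N$ alone.*

*Proof of the Main Theorem.* Let $u$ be the dimension of the common zero set of $R_1$ in $X$. It is bounded by Proposition 4.8. By Proposition 4.2(2), general elements
$$x_1,\dots,x_{n-u}\in R_1,\qquad y_1,\dots,y_u\in R_{i_0}$$
form a system of parameters. So $R$ is a free graded module over $P=\mathbb C[x,y]$. The degrees of a homogeneous basis $b_1=1,b_2,\dots$ have generating polynomial
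$$h(t)\,(1+t+\dots+t^{i_0-1})^u.$$
Hence the number of basis elements and their degrees are bounded.

Expand the structure constants of this basis as polynomials in $y$. Their coefficients are boundedly many forms in $x$ of bounded degree. By [AH] they lie in $\mathbb C[G_1,\dots,G_l]$, where $G_1(x),\dots,G_l(x)$ is a regular sequence of bounded length and bounded degrees.

Put $P'=\mathbb C[G,y]$ and $R'=\bigoplus_aP'b_a$. Then $R'$ is a graded subring of $R$, and
$$R=R'\otimes_{P'}P=R'\otimes_{\mathbb C[G]}\mathbb C[x].$$
The morphism $X\to\operatorname{Spec}R'$ is faithfully flat. Its fibre over the vertex has dimension $n-u-l$, which is positive for large $n$. This fibre therefore contains a smooth point of $X$. By flat descent, $R'$ is regular at its vertex.

Being positively graded, $R'$ is thus a polynomial ring $\mathbb C[z_1,\dots,z_{l+u}]$. It is generated by the $G_a$, $y_a$ and $b_a$, so the $z_a$ have bounded degrees. Write $G_a=Q_a(z)$ in $R'$. Then
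$$R=\mathbb C[x,z]/\bigl(G_1(x)-Q_1(z),\dots,G_l(x)-Q_l(z)\bigr),$$
as required. ∎

**Corollary 4.9.** *Fix $\theta>0$, and consider the manifolds $S$ of the Main Theorem.*

1. *In each dimension their cones lie in a number of irreducible families that is bounded in terms of $\theta$ alone.*
2. *Each $S$ is $(n-2)$-connected and bounds a parallelizable manifold.*
3. *If $S$ is Sasaki–Einstein, its volume density is $D(1-c/n)^n$ for bounded integers $D\ge1$ and $c\ge0$. Every limit of such densities as $n\to\infty$ therefore has the form $De^{-c}$.*

*Proof.* There are boundedly many choices of weights and degrees. For each choice, the complete intersections with an isolated singularity are parametrized by an open subset of a vector space. This gives (1). Part (2) holds for the link of any isolated complete intersection singularity [Ha]. Part (3) is (2.1) with $\beta=1$, $I=n-c$ and $D=H^m$. ∎

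### 4.8. Examples

Fano Fermat hypersurfaces carry Kähler–Einstein metrics (cf. [Ti]). For fixed degree $a$, the density of the cone tends to $ae^{1-a}$ as $n\to\infty$. So the list of types grows without bound as $\theta\to0$.

The dimension must be assumed large. The cone over $\operatorname{Gr}(2,5)$ has density $5^8/7^7>0.47$, and it is not a complete intersection.

Simple connectivity is needed because of $\mathbb C^n/\mu_k$. For that cone, the cover constructed in §4.6 is $\mathbb C^n\setminus0$.

## 5. Discussions

We expect the same phenomenon throughout the moduli spaces of [Od].

**Conjecture 5.1.** *For each $\theta>0$ there is $C(\theta)$ such that every K-polystable Fano cone of density at least $\theta$ has a finite quasi-étale cover with multiplicity and embedding codimension at most $C(\theta)$. If the link is smooth and the dimension is at least $C(\theta)$, this cover can be taken to be a complete intersection.*

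Theorem 3.4 already holds for irregular cones with smooth link. Regularity is used to obtain lines, and to control the Hilbert series in §4.7. For a general cone, the holonomy in §4.5 may be a non-cyclic group, and the Hilbert series receives contributions from orbifold points. The assumption $b_2=0$ enters through Lemma 2.1 and through the fact that lines meet every divisor.

**Question 5.2.** *How fast does $C(\theta)$ grow? Are the number of equations and their degrees $O(\log(1/\theta))$, as the hypersurface examples suggest?*
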